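# Cell-like maps with one-dimensional fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cell-like map of compacta need not be a shape equivalence, and it can raise dimension even if its fibers have dimension at most two. We settle the remaining case: every cell-like map of compacta whose fibers have dimension at most one is a hereditary shape equivalence. Such maps therefore preserve absolute neighborhood retracts and do not raise dimension. In particular, every upper semicontinuous decomposition of a manifold into points and arcs has a finite-dimensional quotient. We deduce this from a Whitehead theorem for arbitrary maps with one-dimensional fibers, which requires no dimension hypothesis on the base. The main step is to show that a map from the total space of such a family to a polyhedron always factors through a sheaf of groupoids on the base.

## 1 Introduction

The Vietoris–Begle theorem and its many relatives are instances of one principle:

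> A proper map whose fibers are homotopically trivial should be an equivalence.

For compacta, that is, compact metrizable spaces, the appropriate language is shape theory. A nonempty compactum is *cell-like* if every map from it to an absolute neighborhood retract (ANR) is null-homotopic. A map $f\colon X\to Y$ of compacta is *cell-like* if all of its fibers are. It is a *hereditary shape equivalence* if $f^{-1}(B)\to B$ is a shape equivalence for every closed $B\subset Y$. In these terms, the principle takes the following form.

**Theorem VB** (see [Anc85, Thm. 5.1]). *A cell-like map of compacta with finite-dimensional, or just countable-dimensional, target is a hereditary shape equivalence.*

By work of Kozlowski [Koz], hereditary shape equivalences preserve ANRs and do not raise dimension. In applications, however, the target is usually a decomposition space, and its dimension is what one wants to find out. The hypothesis on the target cannot simply be dropped. Taylor [Tay75] found a cell-like map that is not a shape equivalence, and Dranishnikov [Dra88] showed that cell-like maps can raise dimension. By a theorem of Dydak and Walsh [DW93], together with the Edwards–Walsh resolution [Wal81], there is even a cell-like map from a two-dimensional compactum onto an infinite-dimensional one.

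Hence, bounding the dimension of the *fibers* by two does not help. On the other hand, a cell-like map with zero-dimensional fibers is a homeomorphism. This leaves the cell-like compacta of dimension at most one, which are precisely the tree-like continua [CC60]. They include points, arcs, dendrites and the pseudo-arc. The positive results that bear on this case, and make no assumption on the target, restrict the domain instead:

1. Kozlowski and Walsh [KW83] showed that cell-like maps defined on $3$-manifolds do not raise dimension.
2. Kozlowski, Row and Walsh [KRW86] treated cell-like maps with one-dimensional fibers on three-dimensional polyhedra. This is the closest predecessor of the present work.
3. Daverman [Dav91] and Daverman and Dranishnikov [DD96] showed that cell-like maps do not raise the dimension of compacta satisfying suitable hereditary asphericity conditions.

These arguments obtain aspherical spaces from the geometry of the domain. High-dimensional manifolds and the Hilbert cube have no such asphericity properties.

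**Question 1.0.1.** Let $f\colon X\to Y$ be a map of compacta whose fibers have dimension at most one.

- **Q(1)** If $f$ is cell-like, is it a hereditary shape equivalence?
- **Q(2)** If $f$ is cell-like, is $\dim Y\le\dim X$, and is $Y$ an ANR whenever $X$ is? In particular, does this hold for decompositions of a sphere or of the Hilbert cube into points and arcs?
- **Q(3)** More generally, can shape equivalences between two such spaces over $Y$ be detected one fiber at a time?

To the best of our knowledge, Q(1) and Q(2) have remained open, even for arcs. Q(3) is their natural extension to fibers that are not cell-like.

### 1.1 Content of this article

We answer all three questions affirmatively.

**Theorem A** (Corollaries 4.1.2, 4.2.1, 4.2.2 and 4.3.4). *Let $f\colon X\to Y$ be a cell-like map of compacta whose fibers have dimension at most one. Then:*

1. *$f$ is a hereditary shape equivalence;*
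2. *$\dim Y\le\dim X$;*
3. *if $X$ is an ANR, or an absolute retract, then so is $Y$.*

*Furthermore, the quotient of an $n$-manifold by an upper semicontinuous decomposition into tree-like continua is a finite-dimensional ANR homology $n$-manifold.*

By the example of Dydak and Walsh, the bound on the fibers is optimal. Part 1 is the case $X'=Y$ of the following answer to Q(3).

**Theorem B** (Theorem 4.1.1). *Let $X\to Y$ and $X'\to Y$ be maps of compacta whose fibers have dimension at most one. Let $h\colon X\to X'$ be a map over $Y$ that restricts to a strong shape equivalence on every fiber. Then $h$ is a strong shape equivalence over every closed subset of $Y$.*

In fact, it suffices to test the fibers against aspherical complexes. Both theorems rest on a structural result which has no hypothesis on the shape of the fibers.

**Theorem C** (Theorem 3.0.1). *Let $f\colon X\to Y$ be a map of compacta whose fibers have dimension at most one. Then every map from $X$ to a finite polyhedron factors, up to homotopy, through a $1$-truncated sheaf of spaces on $Y$.*

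We use Lurie's description of shape and of cell-like maps by sheaves of spaces [Lur09, §§7.1, 7.3.6]. Hereditary shape equivalences over a base are studied in this language by Kremer and Volpe [KV25]. From this point of view, the counterexamples above are possible because equivalences of sheaves on an infinite-dimensional compactum need not be detected on stalks. For truncated sheaves they are, and this is why Theorem C implies Theorem B. The idea of using asphericity to control infinite-dimensional phenomena goes back to [KW83]. Here we extract the asphericity from the fibers alone, in three steps.

1. Maps from a closed subset of a one-dimensional compactum to a connected graph extend. We turn this into a $\pi_1$-injectivity statement for closed subsets of $X$ that holds over all of $Y$ at once (Proposition 3.2.1).
2. By a theorem of J. H. C. Whitehead, gluing aspherical spaces along $\pi_1$-injective maps preserves asphericity. It follows that factorizations through $1$-truncated sheaves can be glued over a union of two closed sets (Proposition 3.3.1).
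3. Up to homotopy, every map to a polyhedron is glued from constant maps over a finite closed cover. Constant maps have canonical factorizations.

## 2 Preliminaries

We fix notation and state the results from the literature that will be used.

### 2.1 Compacta and shape

**Notation 2.1.1.**

- For $f\colon X\to Y$ and subsets $A\subset X$, $B\subset Y$, we write $A_B=A\cap f^{-1}(B)$ and $A_y=A_{\{y\}}$. We write $\dim f\le1$ if $\dim X_y\le 1$ for all $y$. Empty fibers are allowed.
- A *graph* is a finite CW complex of dimension at most one. It may be empty or disconnected.
- A *$1$-type* is a CW complex all of whose components are aspherical.
- $\operatorname{Map}(Z,K)$ is the space of continuous maps with the compact-open topology, and $[Z,K]$ is the set of homotopy classes.

**Recollection 2.1.2.** A map $h\colon Z\to Z'$ of compacta is a *shape equivalence* if $[Z',K]\to[Z,K]$ is bijective for all finite polyhedra $K$. It is a *strong shape equivalence* if
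$$h^*\colon \operatorname{Map}(Z',K)\to\operatorname{Map}(Z,K)$$
is a weak equivalence for all such $K$ (compare [DN02]). By compactness, the respective condition then holds for all CW complexes, and hence for all ANRs. We call $h$ a *$\Pi_1$-equivalence* if $h^*$ is a weak equivalence for all $1$-types $K$.

If $Z$ is cell-like, then $Z\to *$ is a strong shape equivalence. Indeed, evaluation at a point is left inverse to $K\to\operatorname{Map}(Z,K)$. Every map $S^n\to\operatorname{Map}(Z,K)$ is adjoint to a map from $Z$ to the ANR $\operatorname{Map}(S^n,K)$, so it can be homotoped into $K$. Thus evaluation is bijective on components and injective on homotopy groups.

**Recollection 2.1.3** (see [Hu65]). Let $Z$ be a compactum and $A\subset Z$ a closed subset.

1. A map from $A$ to an ANR extends over a neighborhood of $A$. Whether it extends over $Z$ depends only on its homotopy class.
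2. If $\dim Z\le1$, every map from $A$ to a nonempty connected graph extends over $Z$.
3. If $\dim Z\le1$, every map from $Z$ to a CW complex factors up to homotopy through a graph, namely the nerve of a fine open cover without triple intersections.

### 2.2 Sheaves of spaces

**Notation 2.2.1.** We denote by $\mathcal S$ the $\infty$-category of spaces. For a compactum $Z$, we denote by $\operatorname{Shv}(Z)$ the $\infty$-category of sheaves of spaces on $Z$. It is *not* hypercompleted. Its mapping spaces are written $\operatorname{Hom}(-,-)$, and the constant sheaf with value $K$ is written $\underline K$. For closed $A\subset Z$, we write $\Gamma(A;\mathcal F)$ for the space of global sections of the pullback of $\mathcal F$ to $A$.

Pullback, pushforward and sheafification preserve finite limits. In particular, they preserve $n$-truncated objects.

**Recollection 2.2.2.** We use the following four facts.

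- **(S1)** For a CW complex $K$, there is an equivalence $\Gamma(Z;\underline K)\simeq\operatorname{Map}(Z,K)$, natural in $Z$ and $K$ ([Lur09, §7.1], [Lur17, §A.1]).
- **(S2)** For $\mathcal F\in\operatorname{Shv}(Z)$, we have $\Gamma(\emptyset;\mathcal F)\simeq *$, and for closed sets $A_0,A_1$,
$$\Gamma(A_0\cup A_1;\mathcal F)\simeq\Gamma(A_0;\mathcal F)\times_{\Gamma(A_0\cap A_1;\mathcal F)}\Gamma(A_1;\mathcal F).$$
Moreover, $\Gamma(A;\mathcal F)$ is the colimit of the spaces $\Gamma(A';\mathcal F)$ over the closed neighborhoods $A'$ of $A$ ([Lur09, Thm. 7.3.4.9, Cor. 7.1.5.6]).
- **(S3)** Pushforward along a map of compacta commutes with base change along any map of compacta ([Lur09, Cor. 7.3.1.18]). In particular, $(f_*\mathcal F)_y\simeq\Gamma(X_y;\mathcal F)$ for $f\colon X\to Y$.
- **(S4)** A morphism of $n$-truncated sheaves that is an equivalence on all stalks is an equivalence. Indeed, it is $\infty$-connective, and truncated objects are hypercomplete ([Lur09, Lem. 6.5.2.9]).

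### 2.3 Pro-objects

**Recollection 2.3.1** ([Lur09, §5.3]). Let $\mathcal C$ be an essentially small $\infty$-category with finite limits.

- **(P1)** $\operatorname{Pro}(\mathcal C)$ is the opposite of the $\infty$-category of left exact functors $\mathcal C\to\mathcal S$. For $P\in\operatorname{Pro}(\mathcal C)$, the $\infty$-category of morphisms $P\to c$ with $c\in\mathcal C$ is cofiltered, and $P$ is the limit of the resulting diagram.
- **(P2)** For a finite poset $\Lambda$, the functor $\operatorname{Pro}(\operatorname{Fun}(\Lambda,\mathcal C))\to\operatorname{Fun}(\Lambda,\operatorname{Pro}(\mathcal C))$ is an equivalence ([Lur09, Prop. 5.3.5.15]).
- **(P3)** Let $\mathcal J'$ be a full subcategory of a cofiltered $\infty$-category $\mathcal J$. Suppose that every object of $\mathcal J$ receives a morphism from an object of $\mathcal J'$. Then $\mathcal J'$ is cofiltered, and limits over $\mathcal J$ may be computed over $\mathcal J'$.

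To see (P3), note that the vertex of any cone in $\mathcal J$ can be moved into $\mathcal J'$. Hence $\mathcal J'$ and all comma categories $\mathcal J'\times_{\mathcal J}\mathcal J_{/j}$ are cofiltered. The latter are therefore weakly contractible, and [Lur09, Thm. 4.1.3.1] applies.

## 3 Aspherical models for maps with one-dimensional fibers

Throughout this section, $f\colon X\to Y$ is a map of compacta with $\dim f\le1$. For closed $A\subset X$, consider the left exact functor
$$\Gamma_A\colon\operatorname{Shv}(Y)\to\mathcal S,\qquad \Gamma_A(\mathcal G)=\Gamma(A;f^*\mathcal G).$$
A point of $\Gamma_A(\mathcal G)$ should be thought of as a map from $A$ to $\mathcal G$ over $Y$. By (S1), $\Gamma_A(\underline K)\simeq\operatorname{Map}(A,K)$. Our goal is the following precise form of Theorem C.

**Theorem 3.0.1.** *Let $\varphi\colon X\to K$ be a map to a finite polyhedron. Then there are a $1$-truncated sheaf $\mathcal G$ on $Y$, a section $s\in\Gamma_X(\mathcal G)$ and a morphism $\kappa\colon\mathcal G\to\underline K$ such that $\kappa(s)$ is homotopic to $\varphi$.*

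The proof is given at the end of Section 3.3. We first organize all such factorizations into a space.

### 3.1 Faithful morphisms and spaces of factorizations

**Definition 3.1.1.** A map of $1$-types is *faithful* if it is injective on $\pi_1$ at every base point. A morphism of $1$-truncated sheaves on $Y$ is *faithful* if it is so on all stalks. A span $\mathcal G_0\leftarrow\mathcal G_2\to\mathcal G_1$ of $1$-truncated sheaves is *faithful* if both of its morphisms are.

Faithful morphisms are closed under composition, finite products and base change. If a composite $v\circ u$ is faithful, then so is $u$. All of this can be checked on stalks.

**Lemma 3.1.2.** *The pushout in $\operatorname{Shv}(Y)$ of a faithful span is $1$-truncated.*

*Proof.* A map $G\to H$ of $1$-types is faithful if and only if its homotopy fibers are discrete. This holds if and only if its second diagonal
$$G\to G\times_{G\times_HG}G$$
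is an equivalence. By (S4), the second diagonal of a faithful morphism of $1$-truncated sheaves is thus an equivalence of sheaves. Consequently, for every open $U\subset Y$, both maps in
$$\mathcal G_0(U)\leftarrow\mathcal G_2(U)\to\mathcal G_1(U)$$
are faithful maps of $1$-types. The homotopy pushout of this span is a graph of aspherical spaces with injective edge homomorphisms. It is a $1$-type by Whitehead's theorem ([Whi39], [Hat02, Thm. 1B.11]). Hence the pushout in presheaves is $1$-truncated. So is its sheafification, which is the pushout in $\operatorname{Shv}(Y)$. $\square$

Note that it would not have been enough to inspect the stalks of the pushout, since (S4) applies only to sheaves already known to be truncated.

**Construction 3.1.3.** Let $\mathcal T\subset\operatorname{Shv}(Y)$ be the smallest full subcategory that contains the constant sheaves on all graphs and is closed under

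- equivalences and finite limits;
- the functors $\iota_*\iota^*$, where $\iota\colon B\hookrightarrow Y$ is the inclusion of a closed subset;
- pushouts of faithful spans.

It is essentially small. By Lemma 3.1.2, it consists of $1$-truncated sheaves.

For closed $A\subset X$, the left exact functor $\Gamma_A|_{\mathcal T}$ defines an object $P_A\in\operatorname{Pro}(\mathcal T)$, covariantly in $A$. Morphisms $P_A\to\mathcal G$, for $\mathcal G\in\mathcal T$, are the same as points of $\Gamma_A(\mathcal G)$.

Let $F_A\colon\operatorname{Shv}(Y)\to\mathcal S$ be the left Kan extension of $\Gamma_A|_{\mathcal T}$ along $\mathcal T\subset\operatorname{Shv}(Y)$. It comes with a counit $F_A\to\Gamma_A$, natural in $A$. Left Kan extension preserves colimits of functors and preserves corepresentable functors. Hence, for any presentation $P_A\simeq\lim_j\mathcal G^j$ as a cofiltered limit of objects of $\mathcal T$,
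$$F_A(\underline K)\simeq\operatorname*{colim}_j\operatorname{Hom}(\mathcal G^j,\underline K).$$
In particular, every point of $F_A(\underline K)$ is represented by a triple $(\mathcal G,s,\kappa)$ with $\mathcal G\in\mathcal T$, $s\in\Gamma_A(\mathcal G)$ and $\kappa\colon\mathcal G\to\underline K$. The counit sends this point to $\kappa(s)$.

Thus, to prove Theorem 3.0.1, we need to show that $F_X(\underline K)\to\operatorname{Map}(X,K)$ is surjective on components.

### 3.2 Incompressibility of closed subspaces

The next result says that a closed subspace of $X$ is $\pi_1$-injective in $X$, simultaneously over all points of $Y$. It is the only step in the proof of Theorem 3.0.1 that uses the dimension of the fibers.

**Proposition 3.2.1.** *Let $A\subset X$ be closed, $\mathcal G\in\mathcal T$ and $s\in\Gamma_A(\mathcal G)$. Then there are a morphism*
$$(a,b)\colon\mathcal G'\to\mathcal G\times\mathcal H$$
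*in $\mathcal T$ and sections $s'\in\Gamma_A(\mathcal G')$ and $t\in\Gamma_X(\mathcal H)$, such that $b$ is faithful, $a(s')\simeq s$ and $b(s')\simeq t|_A$.*

*Proof.* We first work near a point $y\in Y$. The restriction of $f^*\mathcal G$ to $A_y$ is constant with value $\mathcal G_y$. By (S1) and Recollection 2.1.3(3), the section $s|_{A_y}$ is represented by a composite
$$A_y\xrightarrow{u}L\xrightarrow{\sigma}\mathcal G_y,$$
where $L$ is a graph. If $A_y$ is empty, we take $L$ to be empty. Choose a nonempty connected graph $L^+$ containing $L$ as a subgraph. We claim that $y$ has a closed neighborhood $\iota\colon B\hookrightarrow Y$ with the following properties.

1. The map $u$ extends to $u\colon A_B\to L$, and further to $u^+\colon X_B\to L^+$.
2. The map $\sigma$ is the stalk of a morphism $\sigma\colon\underline L\to\iota^*\mathcal G$ of sheaves on $B$.
3. The sections $\sigma(u)$ and $s|_{A_B}$ are homotopic in $\Gamma_{A_B}(\mathcal G)$.

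Each property persists when $B$ is made smaller. Since $f$ is a closed map, the sets $A_B$ form a neighborhood basis of $A_y$ in $A$, and the sets $X_B$ form one of $X_y$ in $X$.

For property 1, first extend $u$ over some $A_B$. Next, extend $u|_{A_y}$ to a map $X_y\to L^+$ by Recollection 2.1.3(2). Together these give a map $A_B\cup X_y\to L^+$. It extends over a neighborhood, and this neighborhood contains $X_B$ once $B$ has been made smaller.

Property 2 can be achieved because $L$ is a finite complex and $\mathcal G_y$ is the filtered colimit of the spaces $\Gamma(B;\mathcal G)$. The two sections in property 3 are homotopic over $A_y$. By (S2), they are homotopic over $A_B$ for all sufficiently small $B$. This proves the claim.

Now cover $Y$ by finitely many such neighborhoods $\iota_i\colon B_i\hookrightarrow Y$, $1\le i\le r$, with associated data $L_i,L_i^+,u_i,u_i^+,\sigma_i$. Define objects of $\mathcal T$ by
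$$\mathcal E_i=\mathcal G\times_{\iota_{i*}\iota_i^*\mathcal G}\iota_{i*}\underline{L_i},\qquad
\mathcal G'=\mathcal E_1\times_{\mathcal G}\dots\times_{\mathcal G}\mathcal E_r,\qquad
\mathcal H=\prod_{i=1}^r\iota_{i*}\underline{L_i^+}.$$
Let $a\colon\mathcal G'\to\mathcal G$ be the projection. Let $b\colon\mathcal G'\to\mathcal H$ be induced by the projections to the sheaves $\iota_{i*}\underline{L_i}$ and the inclusions $L_i\subset L_i^+$.

By (S3), we have $\Gamma_A(\iota_{i*}\mathcal F)\simeq\Gamma(A_{B_i};f^*\mathcal F)$ for every sheaf $\mathcal F$ on $B_i$, and likewise with $X$ in place of $A$. Hence $s$, $u_i$ and a homotopy as in property 3 define a lift of $s$ to $\Gamma_A(\mathcal E_i)$. These lifts together give $s'$. The maps $u_i^+$ give $t$, and $b(s')\simeq t|_A$ by property 1.

It remains to show that $b$ is faithful. Let $z\in Y$ and $J=\{i\mid z\in B_i\}$. This set is nonempty. The stalk of $\mathcal E_i$ at $z$ is $L_i$ for $i\in J$, and $\mathcal G_z$ otherwise. Thus $b_z$ is the composite
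$$\mathcal G_z\times_{(\mathcal G_z)^J}\prod_{i\in J}L_i\longrightarrow\prod_{i\in J}L_i\longrightarrow\prod_{i\in J}L_i^+.$$
The first map is a base change of the diagonal $\mathcal G_z\to(\mathcal G_z)^J$, which is faithful because $J\neq\emptyset$. The second map is faithful because inclusions of subgraphs are. $\square$

**Remark 3.2.2.** We have no control over the size of $J$, and the stalks of $\mathcal G'$ need not be graphs. However, they are $1$-types no matter how many of the $B_i$ overlap. This is why the dimension of $Y$ plays no role.

**Corollary 3.2.3.** *Let $A_0,A_1\subset X$ be closed and put $A_2=A_0\cap A_1$. Every morphism from the span*
$$P_\bullet=(P_{A_0}\leftarrow P_{A_2}\to P_{A_1})$$
*to a span $\mathcal G_\bullet$ in $\mathcal T$ factors through a faithful span in $\mathcal T$.*

*Proof.* Apply Proposition 3.2.1 to the three components $P_{A_i}\to\mathcal G_i$. We obtain morphisms $\mathcal G_i'\to\mathcal G_i\times\mathcal H_i$ and sections $s_i'$ and $t_i$. Put $\mathcal H=\mathcal H_0\times\mathcal H_1\times\mathcal H_2$ and $t=(t_0,t_1,t_2)$. Replace $\mathcal G'_i$ by $\mathcal G_i'\times\prod_{k\ne i}\mathcal H_k$, using the restrictions of the $t_k$ as the new components of $s_i'$. We may thus assume that $\mathcal H_i=\mathcal H$ and $t_i=t$ for all $i$.

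Since $t$ is defined on all of $X$, it gives a morphism from $P_\bullet$ to the constant span with value $\mathcal H$. We obtain a morphism of spans $P_\bullet\to\mathcal G_\bullet\times\mathcal H$ whose $i$-th component factors through $\mathcal G_i'$. Let $\mathcal G_2''$ be the limit of
$$\mathcal G_0'\to\mathcal G_0\times\mathcal H\leftarrow\mathcal G_2'\to\mathcal G_1\times\mathcal H\leftarrow\mathcal G_1'.$$
The two squares that make up the morphism of spans, together with the three factorizations, define a cone over this diagram with vertex $P_{A_2}$. Therefore $P_\bullet\to\mathcal G_\bullet\times\mathcal H$, and with it the given morphism, factors through
$$\mathcal G_0'\leftarrow\mathcal G_2''\to\mathcal G_1'.$$

We check that this span is faithful. For $i=0,1$, the morphism $\mathcal G_i'\to\mathcal G_i\times\mathcal H$ is faithful, since its second component is. By base change and composition, $\mathcal G_2''\to\mathcal G_2'$ is faithful. Hence so is the composite $\mathcal G_2''\to\mathcal G_2'\to\mathcal H$. This composite factors through $\mathcal G_2''\to\mathcal G_i'$ for $i=0,1$, so these two morphisms are faithful as well. $\square$

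### 3.3 Gluing factorizations

We can now show that the spaces of factorizations satisfy the same gluing law as the spaces of maps.

**Proposition 3.3.1.** *For every space $K$, we have $F_\emptyset(\underline K)\simeq*$, and for closed $A_0,A_1\subset X$,*
$$F_{A_0\cup A_1}(\underline K)\simeq F_{A_0}(\underline K)\times_{F_{A_0\cap A_1}(\underline K)}F_{A_1}(\underline K).$$

*Proof.* The functor $\Gamma_\emptyset$ is corepresented by the initial sheaf, which lies in $\mathcal T$. This gives the first claim.

By (P1), (P2), (P3) and Corollary 3.2.3, the span $P_\bullet$ is a cofiltered limit of faithful spans $\mathcal G^j_\bullet$ in $\mathcal T$. Complete each of these to a pushout square $Q^j$ in $\operatorname{Shv}(Y)$. By the definition of $\mathcal T$, the square $Q^j$ lies in $\mathcal T$.

Filtered colimits of spaces commute with pullbacks. Hence $\operatorname{colim}_j\operatorname{Hom}(Q^j,-)$ is a pullback square of functors on $\mathcal T$. Its underlying cospan is the restriction to $\mathcal T$ of
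$$\Gamma_{A_0}\to\Gamma_{A_0\cap A_1}\leftarrow\Gamma_{A_1}.$$
By (S2), it is therefore the square of restriction maps with initial vertex $\Gamma_{A_0\cup A_1}|_{\mathcal T}$.

Now take left Kan extensions and evaluate at $\underline K$. This identifies the square in the statement with $\operatorname{colim}_j\operatorname{Hom}(Q^j,\underline K)$. Each $\operatorname{Hom}(Q^j,\underline K)$ is a pullback square, because $Q^j$ is a pushout in $\operatorname{Shv}(Y)$ and not merely in $\mathcal T$. Hence so is the colimit. $\square$

*Proof of Theorem 3.0.1.* Embed $K$ in some $\mathbb R^d$. Choose $\varepsilon>0$ and a retraction $\rho$ of the $\varepsilon$-neighborhood of $K$ onto $K$. Cover $X$ by nonempty closed sets $A_1,\dots,A_m$ with $\operatorname{diam}\varphi(A_i)<\varepsilon$. Let $\mathcal N$ be the poset of nonempty sets $I\subset\{1,\dots,m\}$ for which $A_I=\bigcap_{i\in I}A_i$ is nonempty. By induction on $m$, Proposition 3.3.1 and (S2) give
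$$F_X(\underline K)\simeq\lim_{I\in\mathcal N}F_{A_I}(\underline K),\qquad
\operatorname{Map}(X,K)\simeq\lim_{I\in\mathcal N}\operatorname{Map}(A_I,K).$$
Here the empty intersections may be omitted, as both functors take $\emptyset$ to a point.

The terminal sheaf $1$ lies in $\mathcal T$, and $\Gamma_A(1)$ is contractible. We obtain maps
$$K\to\operatorname{Hom}(1,\underline K)\to F_A(\underline K),$$
natural in $A$, which lift the inclusion of the constant maps into $\operatorname{Map}(A,K)$. Passing to limits, we see that
$$c\colon\lim_{I\in\mathcal N}K\longrightarrow\lim_{I\in\mathcal N}\operatorname{Map}(A_I,K)\simeq\operatorname{Map}(X,K)$$
factors through $F_X(\underline K)$. By Construction 3.1.3, it suffices to show that $\varphi$ lies in the image of $c$ up to homotopy.

Let $N=\bigcup_{I\in\mathcal N}\Delta^I$ be the nerve of the cover, and let
$$Z=\bigcup_{I\in\mathcal N}A_I\times\Delta^I\subset X\times N$$
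be the standard model for the homotopy colimit of the $A_I$. The two limits in the definition of $c$ are $\operatorname{Map}(N,K)$ and $\operatorname{Map}(Z,K)$. The maps into the second one are induced by the projections of $Z$ to $N$ and to $X$.

Choose points $x_i\in A_i$. For $(x,\lambda)\in Z$, the point $\sum_i\lambda_i\varphi(x_i)$ lies within $\varepsilon$ of $\varphi(x)$. Thus
$$\psi(\lambda)=\rho\Big(\sum_i\lambda_i\varphi(x_i)\Big)$$
defines a map $N\to K$. The straight-line homotopy, followed by $\rho$, shows that $\psi$ and $\varphi$ become homotopic on $Z$. Hence $c(\psi)\simeq\varphi$. $\square$

**Remark 3.3.2.** For two-dimensional fibers, Theorem 3.0.1 already fails for $S^2\to*$ and $\varphi=\mathrm{id}$. In this example, Proposition 3.2.1 fails for the equator.

## 4 A fiberwise Whitehead theorem and cell-like maps

Theorem 3.0.1 reduces questions about maps into arbitrary polyhedra to questions about truncated sheaves, which can be decided fiber by fiber. We now use this to answer Question 1.0.1.

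### 4.1 Detecting shape equivalences on fibers

**Theorem 4.1.1.** *Let $f\colon X\to Y$ and $f'\colon X'\to Y$ be maps of compacta with $\dim f\le1$ and $\dim f'\le1$. Let $h\colon X\to X'$ satisfy $f'h=f$, and suppose that $h\colon X_y\to X'_y$ is a $\Pi_1$-equivalence for every $y\in Y$. Then $h\colon X_B\to X'_B$ is a strong shape equivalence for every closed $B\subset Y$.*

*Proof.* The hypotheses are preserved by restriction to $B$, so we may assume that $B=Y$. Let $K$ be a finite polyhedron.

We first show that $[X',K]\to[X,K]$ is surjective. Given $\varphi\colon X\to K$, choose $(\mathcal G,s,\kappa)$ as in Theorem 3.0.1. The map $h$ induces a morphism of $1$-truncated sheaves
$$f'_*f'^*\mathcal G\to f_*f^*\mathcal G.$$
By (S3) and (S1), its stalk at $y$ is $\operatorname{Map}(X'_y,\mathcal G_y)\to\operatorname{Map}(X_y,\mathcal G_y)$. This is an equivalence, since $\mathcal G_y$ is a $1$-type. By (S4), the morphism of sheaves is an equivalence. Taking global sections, we find $s'\in\Gamma(X';f'^*\mathcal G)$ with $h^*s'\simeq s$. Then $\kappa(s')$ defines a map $\varphi'\colon X'\to K$ with $\varphi'h\simeq\varphi$.

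To finish, we use a version of Kozlowski's double mapping cylinder argument. For $n\ge0$, form the adjunction space
$$W=(X\times D^n)\cup_{h\times\mathrm{id}}(X'\times S^{n-1}),$$
attached along $X\times S^{n-1}$. This is a compactum over $Y\times D^n$. Its fiber over $(y,z)$ is $X'_y$ if $z\in S^{n-1}$, and $X_y$ otherwise. The natural map $W\to X'\times D^n$ restricts on each fiber to an identity or to a restriction of $h$. Thus it satisfies the hypotheses of the theorem over $Y\times D^n$. By the first part,
$$[X'\times D^n,K]\to[W,K]$$
is surjective.

A map $W\to K$ is the same as a commutative square
$$\begin{array}{ccc}
S^{n-1}&\longrightarrow&\operatorname{Map}(X',K)\\
\downarrow&&\downarrow{\scriptstyle h^*}\\
D^n&\longrightarrow&\operatorname{Map}(X,K).
\end{array}$$
We have shown that every such square is homotopic, through commutative squares, to one that has a diagonal filler. As this holds for all $n\ge0$, the map $h^*$ is a weak equivalence. $\square$

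Strong shape equivalences are $\Pi_1$-equivalences, so this proves Theorem B. Taking $X'=Y$ and using Recollection 2.1.2, we obtain the answer to Q(1).

**Corollary 4.1.2.** *A cell-like map $f$ of compacta with $\dim f\le1$ is a hereditary shape equivalence.*

### 4.2 Dimension of decomposition spaces

The remaining parts of Theorem A follow from Corollary 4.1.2 by arguments that go back to Kozlowski ([Koz], see also [Anc85]). We include them for completeness. For the rest of the article, $f\colon X\to Y$ is a cell-like map of compacta with $\dim f\le1$.

**Corollary 4.2.1.** *We have $\dim Y\le\dim X$.*

*Proof.* Recall that a compactum has dimension at most $n$ if and only if every map from a closed subset to $S^n$ extends. Suppose that $\dim X\le n$, and let $\alpha\colon B\to S^n$ be defined on a closed subset of $Y$. The map $\alpha f\colon X_B\to S^n$ extends over $X$. By Corollary 4.1.2, this extension is homotopic to $\psi f$ for some $\psi\colon Y\to S^n$. By the same corollary, $[B,S^n]\to[X_B,S^n]$ is injective, so $\psi|_B\simeq\alpha$. Hence $\alpha$ extends over $Y$ by Recollection 2.1.3(1). $\square$

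**Corollary 4.2.2.** *Let $N$ be a second countable $n$-manifold without boundary, and let $\mathcal D$ be an upper semicontinuous decomposition of $N$ into tree-like continua, for example into points and arcs. Then $\dim N/\mathcal D\le n$, and $N/\mathcal D$ is an ANR homology $n$-manifold.*

*Proof.* The quotient is metrizable and $\sigma$-compact, and the quotient map is proper and cell-like. By Corollary 4.2.1, every compact subset of $N/\mathcal D$ has dimension at most $n$. The countable sum theorem gives $\dim N/\mathcal D\le n$. Finally, a finite-dimensional image of an $n$-manifold under a proper cell-like map is an ANR homology $n$-manifold (see [Lac77], [Dav86]). $\square$

### 4.3 Approximate sections and absolute neighborhood retracts

**Notation 4.3.1.** Let $M$ be the mapping cylinder of $f$, obtained from $X\times[0,1]$ by collapsing $X\times\{1\}$ to $Y$. We identify $X$ with $X\times\{0\}$ and write $\pi\colon M\to Y$ for the projection.

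**Proposition 4.3.2.** *Let $e\colon X\to E$ be a map to an ANR. Let $O\subset Y\times E$ be an open set containing $(f(x),e(x))$ for all $x\in X$. Then $e$ extends to a map $H\colon M\to E$ with $(\pi(m),H(m))\in O$ for all $m\in M$.*

*Proof.* We first claim that, for closed sets $C\subset B\subset Y$, every map $\alpha$ from $X_B\cup M_C$ to an ANR extends over $M_B$. Put $T=(B\times\{0\})\cup(C\times[0,1])$ and consider
$$q\colon X_B\cup M_C\to T,\qquad [x,\tau]\mapsto(f(x),\tau).$$
Every fiber of $q$ is a point or a fiber of $f$. By Corollary 4.1.2, $\alpha$ factors through $q$ up to homotopy. Since $T$ deformation retracts onto $B\times\{0\}$, the map $\alpha$ is homotopic to the restriction of $\beta\pi$ for some map $\beta$ defined on $B$. As $\beta\pi$ is defined on all of $M_B$, the claim follows from Recollection 2.1.3(1).

By compactness, there are closed sets $B_1,\dots,B_r$ covering $Y$ and open sets $U_i\subset E$ such that $e(X_{B_i})\subset U_i$ and $B_i\times U_i\subset O$. For nonempty $I\subset\{1,\dots,r\}$, write $B_I$ and $U_I$ for the corresponding intersections. We extend $e$ over the sets $M_{B_I}$ one at a time, in order of decreasing $|I|$, in such a way that $H(M_{B_I})\subset U_I$.

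When we reach $I$, the part of $M_{B_I}$ on which $H$ is already defined is $X_{B_I}\cup M_C$, where $C=\bigcup_{J\supsetneq I}B_J$. On this part, $H$ takes values in the ANR $U_I$. The claim provides the required extension. At the end, $H(M_{B_i})\subset U_i$ for every $i$, as desired. $\square$

**Corollary 4.3.3.** *Let $\Phi$ be an upper semicontinuous multivalued map from a compactum to an ANR, whose values are tree-like continua. Then every neighborhood of the graph of $\Phi$ contains the graph of a continuous single-valued map.*

*Proof.* The graph of $\Phi$ is a compactum. Apply Proposition 4.3.2 to its two projections, and restrict $H$ to $Y\subset M$. $\square$

**Corollary 4.3.4.** *If $X$ is an ANR, then so is $Y$. If $X$ is an absolute retract, for example the Hilbert cube, then so is $Y$.*

*Proof.* Fix a metric $d$ on $Y$. By Hanner's criterion [Han51], $Y$ is an ANR if its identity is homotopic, by arbitrarily small homotopies, to maps that factor through ANRs.

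Given $\varepsilon_n>0$, apply Proposition 4.3.2 with $e=\mathrm{id}_X$ and $O=\{(y,x)\mid d(y,f(x))<\varepsilon_n\}$. We obtain a map $s_n\colon Y\to X$ and a homotopy $H_n$ from $\mathrm{id}_X$ to $s_nf$ with
$$d(fH_n(x,\tau),f(x))<\varepsilon_n$$
for all $x$ and $\tau$. In particular, $d(fs_n(y),y)<\varepsilon_n$ for all $y$.

Start with any $\varepsilon_0>0$. Once $s_n$ is chosen, take $\varepsilon_{n+1}\le\varepsilon_n/2$ so small that $s_n$ and $s_nfs_{n+1}$ are joined by a homotopy whose tracks have images under $f$ of diameter less than $\varepsilon_n$. This is possible because $s_n$ and $f$ are uniformly continuous, and sufficiently close maps into the compact ANR $X$ are joined by small homotopies. Follow this homotopy by the reverse of $H_n(s_{n+1}(-),-)$, and compose with $f$. The result is a homotopy from $fs_n$ to $fs_{n+1}$ that stays within $2\varepsilon_n$ of the identity.

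Concatenate these homotopies on the intervals $[1-2^{-n},1-2^{-n-1}]$. Since $\varepsilon_n\to0$, the concatenation extends continuously by the identity at time $1$. Thus $fs_0$ is homotopic to $\mathrm{id}_Y$ through maps within $2\varepsilon_0$ of the identity. As $\varepsilon_0$ was arbitrary, $Y$ is an ANR.

If $X$ is contractible, then $\mathrm{id}_Y\simeq fs_0$ is null-homotopic. Hence $Y$ is a contractible ANR, that is, an absolute retract. $\square$

This answers Q(2) and completes the proof of Theorem A.
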